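# Large data for the focusing Davey–Stewartson II equation: generic scattering, the sharp mass threshold, and resolution into lumps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove four large-data results for the focusing Davey–Stewartson II equation. An open dense set of data in $L^2(\mathbb R^2)$, with no restriction on size, gives global solutions that scatter. Every solution with mass below that of the lump scatters. Every Schwartz solution resolves, along subsequences of times, into radiation and finitely many rational solutions of quantized mass. Explicit Gaussians blow up in finite time with the lump as profile.

## 1. Introduction

Write $z=x_1+ix_2$, $\partial=\frac12(\partial_1-i\partial_2)$, $\Box=\partial^2+\bar\partial^2$ and $M(f)=\int|f|^2$. The operators $\bar\partial^{-1}$ and $\partial^{-1}$ are convolution with $1/\pi z$ and $1/\pi\bar z$. We regard the Schwartz space $\mathcal S$ as a real vector space. The focusing DS II equation is
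$$iu_t+\Box u+2(g+\bar g)u=0,\qquad g=\partial\bar\partial^{-1}|u|^2. \tag{1}$$
It is mass critical. Its **lumps** $Q_c(z)=c/(|c|^2+|z|^2)$, $c\in\mathbb C\setminus\{0\}$, are stationary solutions of mass $\pi$.

After rescaling time, (1) is the case $c_0=-1$, $c_3=1$, $c_2=-2c_1>0$ of the Davey–Stewartson system as written by Başakoğlu [B]. That paper treats the elliptic–elliptic case and records the conjecture of global well-posedness in $H^s$ for all $s\ge0$. Rosenzweig [R] solved this large-data problem for the elliptic–elliptic system, in the defocusing case and below the ground state. Nachman, Regev and Tataru [NRT] solved it for defocusing DS II. For (1), the energy is indefinite and the scattering transform breaks down at so-called exceptional points.

### Previous results for (1)

To my knowledge, the best results are the following.

* Ghidaglia and Saut [GS] proved local well-posedness in $L^2$, and global existence for small mass. Sung [Su] proved global existence under an explicit smallness condition on $\|\hat u_0\|_1\|\hat u_0\|_\infty$. Klein and Saut [KS] note that the precise $L^2$ threshold is unknown.
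* Lakshtanov and Vainberg [LV] constructed global solutions for a dense set of large data, but their solutions are allowed to have singularities.
* Gadyl'shin and Kiselev [GK] and Perry [P] showed that the exceptional point of the lump is unstable. Pelinovsky and Sulem [PS] predicted that localized data generically decay into radiation.
* Ozawa [O] and Taimanov [T] found explicit singular solutions with algebraically decaying data. Blow-up for Gaussians is posed as an open problem in [KS]. Numerically it occurs for radial Gaussians and not for anisotropic ones [KR]. Klein and Stoilov [KSt] conjectured that the profile is the lump and that $\|u(t)\|_\infty\sim(T-t)^{-1}$.

### New results

A solution *scatters forward* if its maximal time $T_+$ is infinite and $e^{-it\Box}u(t)$ converges in $L^2$. Let $\mathcal U\subset L^2$ be the set of data whose solutions are global and scatter in both time directions.

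**Theorem 1 (generic scattering).** The set $\mathcal U\cap\mathcal S$ is dense in $\mathcal S$. Hence $\mathcal U\cap H^s$ is open and dense in $H^s$ for every $s\ge0$.

More precisely, let $a\in\mathcal S$ and let $(f_j)$ have dense span in $\mathcal S$. Let $\xi_j$ be independent real random variables with densities, such that $\sum\xi_jf_j$ converges in $\mathcal S$ almost surely. Then $a+\sum\xi_jf_j\in\mathcal U$ almost surely.

**Theorem 2 (sharp threshold).** If $u_0\in L^2$ and $M(u_0)\le M_0<\pi$, then $u_0\in\mathcal U$ and $\|u\|_{L^4(\mathbb R^3)}\le C(M_0)$.

The lump shows that $\pi$ is optimal.

A **multi-lump** is a quotient $R=q/p$ of polynomials in $(t,x_1,x_2)$ such that $p\ge0$, each $p(t,\cdot)$ has finitely many zeros, and
$$|R|^2=\partial\bar\partial\log p,\qquad iR_t+\Box R+2R\,\Box\log p=0\quad\text{where }p>0. \tag{2}$$
System (2) is Hirota's form of (1). Two sequences $(y_j,\lambda_j)$ and $(y_j',\lambda_j')$ in $\mathbb C\times(0,\infty)$ are *orthogonal* if $\lambda_j/\lambda_j'+\lambda_j'/\lambda_j+|y_j-y_j'|/\lambda_j\to\infty$.

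**Theorem 3 (resolution).** Let $u_0\in\mathcal S$ and $T=T_+\in(0,\infty]$. There are an integer $n\ge0$ and a term $r(t)$ with $M(u_0)=M(r)+\pi n$ for which the following hold. Here $r$ is a fixed $L^2$ function if $T<\infty$, and $r(t)=e^{it\Box}u_+$ if $T=\infty$.

(a) $n=0$ if and only if $u$ scatters forward.

(b) Every sequence $t_j\uparrow T$ has a subsequence along which
$$u(t_j,z)=r(t_j,z)+\sum_{l=1}^{J}\frac{e^{i\operatorname{Re}(\eta_j^lz)}}{\lambda_j^l}\,R^l\Big(0,\frac{z-y_j^l}{\lambda_j^l}\Big)+o_{L^2}(1).$$
The $R^l$ are multi-lumps, and the masses $M(R^l(0))$ are positive multiples of $\pi$ with sum $\pi n$. The sequences $(y^l_j,\lambda^l_j)$ are pairwise orthogonal. If $T<\infty$, then $\eta_j^l=0$ and $\lambda_j^l=o(\sqrt{T-t_j})$. If $T=\infty$, then $\eta_j^l=y_j^l/t_j$ and $\lambda_j^l=o(\sqrt{t_j})$.

(c) If $n=1$, then as $t\uparrow T$,
$$u(t,z)=r(t,z)+e^{i\operatorname{Re}(\eta(t)z)}Q_{c(t)}(z-y(t))+o_{L^2}(1),\qquad |c(t)|\,\|u(t)\|_\infty\to1.$$
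Here $\eta$ is as in (b). Moreover $|c(t)|\lesssim T-t$ if $T<\infty$, and $|c(t)|\lesssim1$ if $T=\infty$.

Put $\mathcal S_{\rm sym}=\{a\in\mathcal S:a(iz)=\overline{a(z)}\}$. This space contains the real radial functions in $\mathcal S$.

**Theorem 4 (blow-up).**

(a) For every positive radial $f\in\mathcal S$ there are $0<A_1<A_2\le A_3\le\dots\to\infty$ such that the solution with data $Af$ blows up in finite time whenever $A_{2j-1}<A<A_{2j}$ for some $j$. For $f=e^{-|z|^2}$ this includes $1.51\le A\le1.8$. There are such blow-up data with mass arbitrarily close to $\pi$.

(b) These Gaussians lie in an open set $\mathcal O\subset\mathcal S_{\rm sym}$ on which $T<\infty$ and Theorem 3(c) holds with $y(t)=0$. On an open dense subset of $\mathcal O$, the ratio $c(t)/(T-t)$ has a finite nonzero limit.

(c) There is a Schwartz solution as in Theorem 3(c) with $T<\infty$ and $|c(t)|\lesssim(T-t)^2$.

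So the Klein–Stoilov rate holds generically in $\mathcal O$, but it is not universal. By Theorem 1, no blow-up is stable under unrestricted perturbations.

The proofs rest on two facts. Potentials whose Dirac operator has a zero mode have codimension four, while spacetime has dimension three. Also, the scattering transform of any Schwartz function loses mass only in integer multiples of $\pi$. Integrability is used throughout. For $n\ge2$ we do not classify the multi-lumps or show that they are independent of the subsequence.

### Standard facts used

We use the Strichartz estimate $\|e^{it\Box}f\|_{L^4(\mathbb R^3)}\lesssim\|f\|_2$ and the usual local theory that follows from it [GS, C]:

* Each $u_0\in L^2$ has a unique maximal solution in $C_tL^2\cap L^4_{t,\rm loc}L^4$. The flow conserves mass and preserves $H^s$ and $\mathcal S$.
* On compact subintervals of its lifespan, the solution depends continuously on $u_0$.
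* Forward scattering is equivalent to $u\in L^4([0,T_+)\times\mathbb C)$, and $\mathcal U$ is open.

The pseudoconformal transformation
$$u(t,z)=t^{-1}e^{i\operatorname{Re}(z^2)/2t}\,v(-1/t,z/t) \tag{3}$$
preserves (1) and the spacetime $L^4$ norm [O]. Up to $o_{L^2}(1)$ as $t\to\infty$, the free waves are exactly the functions $t^{-1}e^{i\operatorname{Re}(z^2)/2t}f(z/t)$ with $f\in L^2$.

Let $X=\{f\in L^4(\mathbb C):\nabla f\in L^{4/3}\}$. We use cocompactness of the Sobolev embedding [So]: if $f_j$ is bounded in $X$ and $\|f_j\|_4\not\to0$, then some rescaled sequence $\lambda_j^{1/2}f_j(y_j+\lambda_j\cdot)$ has a nonzero weak limit point in $X$.

## 2. Zero modes of the Dirac operator

The maps $\partial,\bar\partial:X\to L^{4/3}$ are isomorphisms. Multiplication by $b\in L^2$ is compact from $X$ to $L^{4/3}$, by approximation of $b$ and Rellich's theorem. Hence
$$L_b\psi=(\bar\partial\psi_1-b\psi_2,\ \partial\psi_2+\bar b\psi_1)$$
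is Fredholm of index zero from $X^2$ to $(L^{4/3})^2$. Likewise
$$K_b=\bar\partial^{-1}b\,\partial^{-1}\bar b$$
is compact on $L^4$, and it depends continuously on $b\in L^2$. Operator norms without a subscript are taken on $L^4$.

Eliminating $\psi_2$ identifies $\ker L_b$ with $\ker(I+K_b)$. A nonzero element of $\ker L_b$ is a *zero mode*. Let $\Sigma\subset L^2$ be the set of potentials that have one.

If $L_b\psi=0$, then $\psi'=(-\bar\psi_2,\bar\psi_1)$ is also a solution. Under the bilinear pairing, the annihilator of the range of $L_b$ is $\ker L_{\bar b}$. If $L_{\bar b}\varphi=0$ and $L_b\psi=0$, then
$$\bar\partial(\varphi_1\psi_1)=b\varphi_1\psi_2+\bar b\varphi_2\psi_1=-\partial(\varphi_2\psi_2). \tag{4}$$

The first lemma is a version, for $L^2$ potentials, of the Willmore inequality for Dirac operators; compare [FLPP].

**Lemma 2.1.** If $b\in L^2$ has a zero mode $\psi$, then $\psi\ne0$ almost everywhere and $M(b)\ge\pi$.

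*Proof.* Put $m=(\psi_1,\bar\psi_2)$ and $\rho=|m|^2$. Then $\bar\partial m=b(\bar m_2,-\bar m_1)$. So $\langle\bar\partial m,m\rangle=0$ for the Hermitian product on $\mathbb C^2$, and $|\bar\partial m|^2=|b|^2\rho$. For smooth $b$ and $\psi$, these relations give
$$\partial\rho=\langle\partial m,m\rangle,\qquad\partial\bar\partial\rho=|\partial m|^2-|b|^2\rho.$$
By Cauchy–Schwarz,
$$\partial\bar\partial\log(\rho+\varepsilon)\ge-|b|^2\qquad(\varepsilon>0). \tag{5}$$

For general $b$, take a disc $B$ with $\|b1_B\|_2$ small, and $b_j\in C_c^\infty(B)$ converging to $b1_B$ in $L^2$. By a Neumann series, $\psi^j=L_{b_j}^{-1}L_{b1_B}\psi$ is defined and converges to $\psi$ in $X^2$. It solves $L_{b_j}\psi^j=0$ in $B$, so it is smooth there. Thus (5) holds in distributions.

On any disc $B$, add the potential $\pi^{-1}\log|\cdot|^2*(|b|^21_B)$ to $\log(\rho+\varepsilon)$. The result is subharmonic and decreases as $\varepsilon\downarrow0$. Since $\psi\not\equiv0$, the limit is subharmonic on large discs. Hence $\log\rho\in L^1_{\rm loc}$, which proves the first claim.

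By monotonicity of circle means, the mean of $\log\rho$ on $|z|=r$ is at least $-C-\frac2\pi M(b)\log r$ for almost every large $r$. By Jensen's inequality, the mean of $|\psi|^p$ is at least $c\,r^{-pM(b)/\pi}$.

On the other hand, $\psi\in L^p$ for every $p\in(2,4]$. To see this, write $b=b'+b''$, with $b'$ compactly supported and $b''$ small in $L^2$. Then $L_{b''}\psi$ is compactly supported and in $L^{4/3}$. The Neumann series for $L_{b''}^{-1}$ applied to it converges in $L^p\cap L^4$, by the Hardy–Littlewood–Sobolev inequality.

Therefore $pM(b)/\pi>2$. Let $p\downarrow2$. ∎

Define the unimodular functions
$$E_z(k)=e^{zk-\bar z\bar k}=E_k(z),\qquad e_{t,z}(k)=E_z(k)\,e^{-it(k^2+\bar k^2)}.$$

**Lemma 2.2.**

(a) If $M_0<\pi$, then $\sup_{M(b)\le M_0}\|(I+K_b)^{-1}\|<\infty$.

(b) If $f_j\to f$ in $L^2$, $|t_j|+|z_j|\to\infty$ and $b_j=e_{t_j,z_j}f_j$, then $\|K_{b_j}\|\to0$.

*Proof.* The norms involved are invariant under $b\mapsto\lambda b(y+\lambda\cdot)$, $\psi\mapsto\lambda^{1/2}\psi(y+\lambda\cdot)$.

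(a) Otherwise there are $b_j$ and $h_j$ with $M(b_j)\le M_0$, $\|h_j\|_4=1$ and $(I+K_{b_j})h_j\to0$. Put $\psi^j=(-K_{b_j}h_j,\,-\partial^{-1}(\bar b_jh_j))$. This sequence is bounded in $X^2$, with $\|\psi_1^j\|_4\to1$ and $L_{b_j}\psi^j\to0$.

After rescaling and passing to a subsequence, $\psi^j\rightharpoonup\psi\ne0$ and $b_j\rightharpoonup b$. Since $\psi^j\to\psi$ in $L^2_{\rm loc}$, we get $L_b\psi=0$. This contradicts Lemma 2.1.

(b) Every sequence of rescalings of $b_j$ tends weakly to zero. If the rescaling parameters leave all compact sets, this holds already for $|b_j|$. If they converge, it holds because $e_{t_j,z_j}\to0$ weak-$*$ in $L^\infty$.

Let $h_j$ be bounded in $L^4$. After any rescaling, $\partial^{-1}(\bar b_jh_j)$ is precompact in $L^2_{\rm loc}$, so $K_{b_j}h_j\rightharpoonup0$ in $X$. Cocompactness gives $\|K_{b_j}h_j\|_4\to0$. ∎

The idea of proving uniform resolvent bounds by concentration compactness comes from [NRT].

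**Lemma 2.3 (codimension four).**

(a) Let $\chi$ and $\varphi$ be zero modes for $b$ and $\bar b$ respectively. Then the real part of
$$\Lambda_{\varphi,\chi}(\beta)=\int(\bar\beta\varphi_2\chi_1-\beta\varphi_1\chi_2)$$
is a nonzero functional of $\beta\in L^2$.

(b) There are countably many open sets $U_l\subset L^2$ and smooth submersions $F_l:U_l\to\mathbb R^4$ such that $\Sigma\subset\bigcup_lF_l^{-1}(0)$.

*Proof.* (a) If the real part vanishes, then $\varphi_1\chi_2=\overline{\varphi_2\chi_1}$. The middle term of (4) is then real. So $\varphi_1\chi_1+\overline{\varphi_2\chi_2}$ is entire. It lies in $L^2$, hence it vanishes. But
$$|\varphi|^2|\chi|^2=|\varphi_1\chi_1+\overline{\varphi_2\chi_2}|^2+|\varphi_1\chi_2-\overline{\varphi_2\chi_1}|^2.$$
Thus $|\varphi||\chi|=0$ almost everywhere, contrary to Lemma 2.1.

(b) Let $b_0\in\Sigma$ and $d=\dim_{\mathbb C}\ker L_{b_0}$. Choose bases $(\varphi^i)$ of $\ker L_{\bar b_0}$ and $(\chi^j)$ of $\ker L_{b_0}$, with $\chi^2=(\chi^1)'$. This is possible because $\chi^1$ and $(\chi^1)'$ are pointwise orthogonal.

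Lyapunov–Schmidt reduction gives a smooth $d\times d$ matrix $\mathcal A(b)$ near $b_0$ with
$$\dim\ker\mathcal A(b)=\dim\ker L_b,\qquad d\mathcal A_{ij}(b_0)=\Lambda_{\varphi^i,\chi^j}.$$
Put $F=(\mathcal A_{11},\mathcal A_{12})\in\mathbb C^2$. If $dF(b_0)$ were not onto, then $\operatorname{Re}\Lambda_{\varphi^1,\,c_1\chi^1+c_2\chi^2}$ would vanish for some $(c_1,c_2)\neq0$. This contradicts (a).

So $F$ is a submersion near $b_0$. It vanishes at every nearby $b$ with $\dim\ker L_b=d$. For each $d$, countably many such neighbourhoods cover $\{b:\dim\ker L_b=d\}$. ∎

## 3. The scattering transform of a large Schwartz function

We first record a fact from potential theory.

**Lemma 3.1.** Let $\tau\not\equiv0$ be smooth and real on $\mathbb C$, and suppose $w:=\partial\bar\partial\log|\tau|\ge0$ where $\tau\ne0$. Then $\tau$ does not change sign, its zeros are isolated and have finite even orders $2n(z)$, and
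$$\partial\bar\partial\log|\tau|=w+\pi\sum n(z)\delta_z$$
as measures. If $\tau$ is a polynomial, the total mass is $\frac\pi2\deg\tau\in\pi\mathbb Z$. If functions $\tau_j$ satisfying the same hypotheses converge to $\tau$ in $C^\infty_{\rm loc}$, the corresponding measures converge vaguely.

*Proof.* The function $\log|\tau|$ is subharmonic, since the sub-mean inequality is trivial at zeros of $\tau$. The atom of $\partial\bar\partial\log|\tau|$ at $z_0$ has mass
$$\frac\pi2\lim_{r\to0}\frac{\max_{|z-z_0|=r}\log|\tau|}{\log r},$$
which is $\pi/2$ times the order of vanishing. The measure is locally finite, so the zeros are isolated and of finite order. Their complement is connected. Hence $\tau$ has one sign and the orders are even.

The same limit as $r\to\infty$ gives the total mass. For the last claim, apply Green's formula on small circles around the zeros of $\tau$. ∎

Potentials are now functions of $k$. Let $H=L^2(\langle k\rangle^{-4}dk)$, which contains $L^4$ and the constants. For $b\in\mathcal S$, the antilinear operator $C_bf=\bar\partial^{-1}(b\bar f)$ maps $H$ to $L^4$, and $K_b=C_b^2$. The kernel of $K_b$ is bounded by $C|b(k')|(1+\log_+|k-k'|^{-1})$, so $K_b$ is Hilbert–Schmidt on $H$. Set
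$$D(b)={\det}_2(I+K_b)=\prod_j(1+\mu_j)e^{-\mu_j},$$
where the $\mu_j$ are the eigenvalues of $K_b$.

Both $\det_2(I+K)$ and $\det_2(I+K)(I+K)^{-1}$ are entire functions of the Hilbert–Schmidt operator $K$ [Si]. We have $D(b)=0$ exactly when $b\in\Sigma$. The number $D(b)$ is real, because $C_b$ exchanges the generalized eigenspaces of $\mu\neq0$ and $\bar\mu$. If $\|K_b\|<1$, then $D(b)>0$, by continuity along $\lambda b$ for $0\le\lambda\le1$.

For $b\in\mathcal S\setminus\Sigma$, the *normalized solution* of $L_b\psi=0$ is
$$\psi_1=(I+K_b)^{-1}1=1+\bar\partial^{-1}(b\psi_2),\qquad\psi_2=-\partial^{-1}(\bar b\psi_1).$$
It is smooth, and
$$\bar\psi_2=-(I+K_b)^{-1}\bar\partial^{-1}b. \tag{6}$$
Expanding the Cauchy kernels as $k\to\infty$ gives
$$\psi_1\sim1+\frac{\alpha}{k}+\cdots,\qquad\psi_2\sim-\frac{\kappa}{\bar k}-\frac{\kappa_2}{\bar k^2}-\cdots,\qquad\alpha=\frac1\pi\int b\psi_2,\quad\kappa(b)=\frac1\pi\int\bar b\psi_1.$$
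Since $b\notin\Sigma$, any solution of the form $(c_1,c_2)+O(|k|^{-1})$ equals $c_1\psi+c_2\psi'$. We call this the *Liouville property*.

For $a\in\mathcal S$ define the exceptional set, the scattering transform and its linear part by
$$Z(a)=\{z:E_za\in\Sigma\},\qquad Sa(z)=\kappa(E_za)\quad(z\notin Z(a)),\qquad\hat a(z)=\frac1\pi\int\overline{E_za}.$$
By Plancherel's theorem, $M(\hat a)=M(a)$. Let $\mathcal G=\{a\in\mathcal S:Z(a)=\emptyset\}$.

The algebra in Step 2 below is the classical $\bar\partial$-method [FA, Su]. The determinant identity in Step 3 is of the type used in [P].

**Proposition 3.2.** Let $s\in\mathcal S$ be arbitrary. Put $s_t=e_{t,0}s$ and $u(t,z)=Ss_t(z)$.

(i) Locally uniformly in $t$, the set $Z(s_t)$ is bounded, and $u$ and all its derivatives decay rapidly as $z\to\infty$.

(ii) There are smooth functions $\tau\ge0$ and $N$ on $\mathbb R\times\mathbb C$ with $u=N/\tau$ and $\{\tau(t,\cdot)=0\}=Z(s_t)$. Where $\tau>0$,
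$$|u|^2=\partial\bar\partial\log\tau,\qquad iu_t+\Box u+2u\,\Box\log\tau=0. \tag{7}$$
Also $\partial\log\tau\to0$ as $z\to\infty$.

(iii) Each $Z(s_t)$ is finite. If $2n(z)$ is the order of the zero of $\tau(t,\cdot)$ at $z$, then
$$M(s)=M(u(t))+\pi\sum_{z\in Z(s_t)}n(z). \tag{8}$$

*Proof.* Put $b=e_{t,z}s$, and work on the open set $\Omega$ of $(t,z)$ for which $b\notin\Sigma$.

*Step 1: estimates.* We have $K_b=\bar\partial_k^{-1}s_tG_z\bar s_t$, where $G_z=E_z\partial_k^{-1}\bar E_z$ is convolution with $E_z(k)/\pi\bar k$. Thus $G_z:W^{m,4/3}\to W^{m,4}$ is bounded uniformly in $z$.

Every $(t,z)$-derivative of $K_b$ is a sum of operators $\bar\partial_k^{-1}f_1G_zf_2$, with $f_1,f_2\in\mathcal S$ independent of $z$. These map $Y_m=\mathbb C\oplus W^{m,4}$ to $W^{m+1,4}$, uniformly in $z$. Moreover, writing $K=K_b$,
$$(I+K)^{-1}=\sum_{i=0}^m(-K)^i+(-K)^m(I+K)^{-1}(-K).$$
So a bound for $(I+K_b)^{-1}$ on $L^4$ gives one on $Y_m$. It therefore bounds every $(t,z)$-derivative of $\psi_1$ in every $Y_m$.

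Such a bound holds on compact subsets of $\Omega$, and for large $|z|$ by Lemma 2.2(b). Integration by parts in $u=\pi^{-1}\int\bar E_z\bar s_t\psi_1$ now proves (i).

Next, $E_z\psi_2=-G_z(\bar s_t\psi_1)$ and $G_zf=(G_z\partial_kf-f)/z$. As $z\to\infty$, this gives, in every $Y_m$,
$$\psi_1=1+O(|z|^{-1}),\qquad E_z\psi_2=\bar s_t/z+O(|z|^{-2}). \tag{9}$$
In particular $\alpha=M(s)/\pi z+O(|z|^{-2})$.

*Step 2: equations.* From here on, $\partial$ and $\bar\partial$ without a subscript act on $z$. Let $\theta=zk-itk^2$. The pair $(e^{-\theta}\psi_1,e^{-\bar\theta}\psi_2)$ solves the Dirac system with potential $s$, which does not depend on $(t,z)$. Hence the following operators preserve solutions of $L_b\psi=0$:
$$\nabla_z=\operatorname{diag}(\partial-k,\ \partial),\quad\nabla_{\bar z}=\operatorname{diag}(\bar\partial,\ \bar\partial-\bar k),\quad\nabla_t=\operatorname{diag}(\partial_t+ik^2,\ \partial_t-i\bar k^2).$$
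As $k\to\infty$, $\nabla_{\bar z}\psi\to(0,u)$. The Liouville property gives
$$\bar\partial\psi_1=-u\bar\psi_2,\qquad(\bar\partial-\bar k)\psi_2=u\bar\psi_1. \tag{10}$$
Comparing coefficients, $\bar\partial\alpha=|u|^2$ and $\kappa_2=\bar\partial u+u\bar\alpha$.

The solution $(\nabla_t-i\nabla_z^2+i\nabla_{\bar z}^2)\psi$ equals
$$(\partial_t-i\partial^2+i\bar\partial^2)\psi+(2ik\,\partial\psi_1,\ -2i\bar k\,\bar\partial\psi_2).$$
It tends to $(2i\partial\alpha,\,2i\bar\partial u)$, so it equals $2i(\partial\alpha)\psi+2i(\bar\partial u)\psi'$. The coefficient of $1/\bar k$ in the second component gives
$$-(\partial_t-i\partial^2+i\bar\partial^2)u+2i\bar\partial\kappa_2=-2iu\,\partial\alpha+2i\bar\alpha\,\bar\partial u.$$
Substituting for $\kappa_2$, we obtain $iu_t+\Box u+2(\partial\alpha+\overline{\partial\alpha})u=0$.

*Step 3: the determinant.* Differentiating $E_z(k-k')$ in $\bar z$ cancels the denominator in the kernel of $G_z$. Thus $\bar\partial K_b$ is the rank-one operator $f\mapsto-\pi^{-1}(\int\bar bf)\,\bar\partial_k^{-1}b$. By (6),
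$$\bar\partial\log|D(b)|=\operatorname{tr}\big[((I+K_b)^{-1}-I)\,\bar\partial K_b\big]=\bar\alpha-\bar\alpha_0,\qquad\alpha_0=-\frac1\pi\int b\,\partial_k^{-1}\bar b.$$
The same differentiation gives $\bar\partial\alpha_0=|\widehat{s_t}|^2$, and $\alpha_0=O(|z|^{-1})$ as in (9). Hence $\alpha_0=\partial h$ for the smooth real function $h=\pi^{-1}\log|\cdot|^2*|\widehat{s_t}|^2$.

Put $\tau=D(b)e^h$ and $N=\tau u$. Both extend smoothly to all $(t,z)$, and $\partial\log|\tau|=\alpha$ on $\Omega$. By Step 2, Lemma 3.1 applies to $\tau(t,\cdot)$. Since $\tau>0$ for large $z$, we get $\tau\ge0$, the equations (7), and the finiteness of $Z(s_t)$.

The total mass of $\partial\bar\partial\log\tau$ is $\lim_{r\to\infty}\frac1{2i}\oint_{|z|=r}\alpha\,dz=M(s)$. This is (8). ∎

**Proposition 3.3.** The set $\mathcal G$ is open in $\mathcal S$. The map $S:\mathcal G\to\mathcal G$ is smooth, preserves mass, and satisfies $S\circ S=I$. In particular, each $dS(a)$ is an automorphism of $\mathcal S$.

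*Proof.* By Step 1 above, $a\mapsto(z\mapsto K_{E_za})$ is a continuous quadratic map from $\mathcal S$ into the Banach algebra $C_b^m(\mathbb C;\mathcal L(Y_m))$. The element $I+K$ is invertible in this algebra exactly when $a\in\mathcal G$. Inversion is smooth on the open set of invertible elements. So $\mathcal G$ is open and $S:\mathcal G\to\mathcal S$ is smooth.

Let $s\in\mathcal G$ and $u=Ss$. By (8), $M(u)=M(s)$. Fix $k\notin Z(u)$. By (10), the function $z\mapsto(\psi_1,-\overline{E_z\psi_2})$ solves the Dirac system with potential $E_ku$. By (9), it is the normalized solution, and $Su(k)=s(k)$.

Since $Z(u)$ is finite, $M(Su)=M(s)=M(u)$. Applying (8) to $u$ shows that $Z(u)=\emptyset$. ∎

The next estimate and its proof are from [NRT]. Let $\mathcal M$ be the Hardy–Littlewood maximal operator.

**Lemma 3.4.** For $a\in\mathcal S$ and $z\notin Z(a)$,
$$|Sa(z)|\lesssim\big(1+M(a)\,\|(I+K_{E_za})^{-1}\|\big)\,\mathcal M\hat a(z).$$

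*Proof.* Let $b=E_za$. Splitting frequencies at radius $\lambda$ gives $|\bar\partial^{-1}b(k)|\lesssim\lambda\,\mathcal M\hat a(z)+\lambda^{-1}\mathcal Mb(k)$. Optimizing in $\lambda$ gives $\|\bar\partial^{-1}b\|_4^2\lesssim\|b\|_2\,\mathcal M\hat a(z)$. The same bound holds for $\bar b$. Now use
$$Sa(z)=\hat a(z)-\frac1\pi\int(\bar\partial^{-1}\bar b)\,b\,\psi_2,$$
Hölder's inequality and (6). ∎

**Proposition 3.5.** Let $u_0\in\mathcal G$ and $s=Su_0$. Then $T_+=\inf\{t>0:s_t\notin\mathcal G\}$, and $u(t)=Ss_t\in\mathcal G$ on $[0,T_+)$. If $T_+=\infty$, then $u$ scatters forward. The same statements hold backward in time.

*Proof.* Let $T$ be the infimum. On $[0,T)$, Proposition 3.2 gives $\partial\log\tau=\bar\partial^{-1}|Ss_t|^2$. So $Ss_t$ is a Schwartz solution of (1) with data $u_0$.

If $T<\infty$, then $Ss_t\to Ss_T$ off a finite set, while $M(Ss_T)\le M(u_0)-\pi$. The solution therefore has no $L^2$ limit at $T$, and $T_+=T$.

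If $T=\infty$, continuity and Lemma 2.2(b) bound $(I+K_{e_{t,z}s})^{-1}$ uniformly for $t\ge0$ and $z\in\mathbb C$. Since $\widehat{s_t}=e^{it\Box}\hat s$, Lemma 3.4 gives
$$|u(t,z)|\le C\,\mathcal M(e^{it\Box}\hat s)(z). \tag{11}$$
The Strichartz estimate then gives $u\in L^4([0,\infty)\times\mathbb C)$. ∎

## 4. Proofs of Theorems 1 and 2

**Proof of Theorem 2.** Let $u_0\in\mathcal S$ with $M(u_0)\le M_0$. By Lemma 2.1, $u_0$ and all $s_t$ lie in $\mathcal G$. By Lemma 2.2(a), the constant in (11) depends only on $M_0$. Hence $\|u\|_{L^4(\mathbb R^3)}\le C(M_0)$.

For $u_0\in L^2$, approximation and continuous dependence give the same bound on every compact subinterval of the lifespan. So the solution is global and scatters. ∎

**Proof of Theorem 1.** Let $u_0\in\mathcal S\setminus\mathcal U$. By Proposition 3.5 and Lemma 2.3(b), one of the following holds for some $l$:

* $F_l(E_zu_0)=0$ for some $z$;
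* $u_0\in\mathcal G$ and $F_l(e_{t,z}Su_0)=0$ for some $(t,z)$.

Each of these countably many conditions has the form "$G(p,u_0)=0$ for some $p\in\mathbb R^d$". Here $d\le3$, and $G$ is a smooth map from an open subset of $\mathbb R^d\times\mathcal S$ to $\mathbb R^4$.

The derivative of $G$ in $u_0$ is onto. Indeed, $dF_l$ is onto, $\mathcal S$ is dense in $L^2$, and both $dS$ and multiplication by $e_{t,z}$ are automorphisms of $\mathcal S$. By density, at each point the derivative is already onto when restricted to $V_m=\operatorname{span}(f_1,\dots,f_m)$, for some $m$.

Let $\mathcal B_m$ be the set of $u_0$ for which there is a $p$ with $G(p,u_0)=0$ and with this restriction onto. It is the projection along $\mathbb R^d$ of a locally closed set, so it is an $F_\sigma$ set.

Fix $a'\in\mathcal S$. The set of $\xi\in\mathbb R^m$ with $a'+\sum_{j\le m}\xi_jf_j\in\mathcal B_m$ is the projection of a smooth manifold of dimension $d+m-4<m$. It is therefore Lebesgue null. Conditioning on $(\xi_j)_{j>m}$ shows that $\mathcal B_m$ has probability zero. Taking the countable union proves the almost sure statement.

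For density, take each $\xi_j$ uniform on a sufficiently small interval about $0$. Then $\sum\xi_jf_j$ lies in any prescribed neighbourhood of zero. ∎

## 5. Proof of Theorem 3

In Sections 5.1–5.3, let $s\in\mathcal S$ and $T\in\mathbb R$, with $s_t\in\mathcal G$ for $t<T$ near $T$. Put
$$u(t)=Ss_t,\qquad u^*=Ss_T,\qquad Z=Z(s_T),\qquad n=\sum_{z\in Z}n(z).$$
By Proposition 3.2, $M(u(t))=M(u^*)+\pi n$. Also $u(t)\to u^*$ in $L^2\cap L^\infty$ outside every neighbourhood of $Z$. Finally,
$$\tau\,\partial\bar\partial\tau-|\partial\tau|^2=|N|^2\quad\text{everywhere}. \tag{12}$$
We first prove (b) and (c) for such solutions, with $r=u^*$.

### 5.1. Blow-up limits

Fix $t_j\uparrow T$. A *frame* is a sequence $(y_j,\lambda_j)$ with $y_j$ bounded and $\lambda_j\to0$. Set
$$u_j(\sigma,\zeta)=\lambda_j\,u(t_j+\lambda_j^2\sigma,\ y_j+\lambda_j\zeta).$$

**Lemma 5.1.** Along a subsequence there is a multi-lump $R$, possibly zero, with the following properties.

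(i) $u_j(0)\to R(0)$ almost everywhere, and $M(R(0))\in\pi\mathbb Z$.

(ii) $|u_j(0)|^2$ converges vaguely to $|R(0)|^2$ plus finitely many atoms with masses in $\pi\mathbb Z$.

(iii) If $R(0)\ne0$, then $\lambda_j^2/(T-t_j)\to0$.

We call $R(0)$ the *profile* of the frame.

*Proof.* Assume $y_j\to y$, and let $m\ge0$ be the order of vanishing of $\tau(T,\cdot)$ at $y$. Write $u_j=N_j/\tau_j$, where $\tau_j$ and $N_j$ are $\tau$ and $\lambda_jN$ in the variables $(\sigma,\zeta)$. They satisfy (7) and (12).

Let $p_j,q_j$ be their Taylor polynomials of degree $m$ at the origin. On bounded sets, $\tau_j-p_j$ and $N_j-q_j$ are $O(\lambda_j^{m+1})$ with all derivatives. Write $\|\cdot\|$ for the coefficient norm of a polynomial. The terms of degree $m$ in $\zeta$ show that
$$d_j(\sigma):=\|p_j(\sigma,\cdot)\|\gtrsim\lambda_j^m.$$
By (12), $\mu_j(\sigma):=\|q_j(\sigma,\cdot)\|/d_j(\sigma)$ is bounded on bounded intervals.

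Hence, for bounded $\sigma_j$, a subsequence of $(\tau_j,N_j)(\sigma_j,\cdot)/d_j(\sigma_j)$ converges in $C^\infty_{\rm loc}$. The limit is a pair of polynomials $(\tilde p,\tilde q)$ satisfying (12), with $\tilde p\ge0$ and $\|\tilde p\|=1$. Call any such $\tilde p$ a *limit polynomial*. By Lemma 3.1 it has finitely many zeros. Taking $\sigma_j=0$ and applying Lemma 3.1 proves (i) and (ii), with $\tilde q/\tilde p$ in place of $R(0)$.

We claim that, along a subsequence, the zeros of all limit polynomials lie in one null set $Y$. Any three coefficients of $p_j(\sigma,\cdot)$ are polynomials in $\sigma$ of degree at most $m$. By counting dimensions, they satisfy a nontrivial homogeneous polynomial relation of degree $2m+1$. Normalize these finitely many relations and pass to a subsequence along which they converge.

All limit polynomials then lie in a real algebraic cone on which any three coordinates are algebraically dependent. This cone has dimension at most two, so its unit vectors form a set of dimension at most one. Let $Y$ consist of the zeros of those unit vectors that have finitely many zeros. Then $Y$ is semialgebraic of dimension at most one, which proves the claim.

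Fix $\zeta\notin Y$ and a bounded interval $I$. By compactness, $\tau_j(\sigma,\zeta)\gtrsim d_j(\sigma)$ on $I$ for large $j$. The second equation in (7) now gives
$$|\partial_\sigma u_j(\sigma,\zeta)|\le C_{\zeta,I}\,(\mu_j(\sigma)+\lambda_j),\qquad\sigma\in I. \tag{13}$$

To construct $R$, divide $(\tau_j,N_j)$ by the norm of $p_j$ as a polynomial in $(\sigma,\zeta)$. A subsequence converges to polynomials $(p,q)$ that satisfy (2), with $p\ge0$ and $p\not\equiv0$.

If $p(\sigma_0,\cdot)\equiv0$, the highest power of $\sigma-\sigma_0$ dividing $p$ is even. By (12), it also divides $q$. Cancel all such factors. Then Lemma 3.1 shows that $R=q/p$ is a multi-lump.

For almost every $\zeta$, the functions $u_j(\cdot,\zeta)$ are equicontinuous by (13), and they converge to $R(\sigma,\zeta)$ for small $\sigma\ne0$. So they also converge at $\sigma=0$. This proves (i) and (ii).

For (iii), suppose that $\sigma_j=(T-t_j)/\lambda_j^2$ is bounded along a subsequence. Then $u_j(\sigma_j)=\lambda_ju^*(y_j+\lambda_j\cdot)\to0$ in $L^2_{\rm loc}$, so $\mu_j(\sigma_j)\to0$.

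Choose finitely many points $\zeta_i\notin Y$ such that a polynomial of degree at most $m$ is determined by its values at them. On bounded intervals,
$$\lambda_j+\sum_i|u_j(\sigma,\zeta_i)|\asymp\lambda_j+\mu_j(\sigma).$$
By (13) and Gronwall's inequality, $\mu_j(0)\to0$. Hence $R(0)=0$. ∎

### 5.2. The profiles carry all the lost mass

Profiles are weak $L^2$ limits, and a nonzero profile has mass at least $\pi$. So at most $M(s)/\pi$ pairwise orthogonal frames can have nonzero profiles. Choose a subsequence and such a family of frames whose size $J$ is maximal. Their centres approach $Z$.

Let $R_j^l$ be the $l$-th profile, rescaled back to the original variables, and put
$$\rho_j=u(t_j)-u^*-\sum_lR_j^l.$$
In the original variables, and in each chosen frame, $\rho_j\to0$ locally in measure. Hence $|\rho_j|\rightharpoonup0$ in $L^2$ in each of them. Together with orthogonality, this gives
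$$|u(t_j)|^2-|u^*|^2-\sum_l|R_j^l|^2-|\rho_j|^2\to0\quad\text{in }L^1. \tag{14}$$

Suppose that $\|\rho_j\|_2\not\to0$. The mass of $\rho_j$ concentrates at the finite set $Z$. So along a subsequence there are $\delta\in(0,\pi)$ and a frame $(y_j,\lambda_j)$ with
$$\int_{B(y_j,\lambda_j)}|\rho_j|^2=\sup_y\int_{B(y,\lambda_j)}|\rho_j|^2=\delta.$$
In this frame, a vague limit $\nu$ of $|\rho_j|^2$ is nonzero and has no atom of mass greater than $\delta$.

Pass to a further subsequence. The new frame is either equivalent to exactly one chosen frame, or orthogonal to all of them. In the first case, its profile is a rescaling of the profile of that frame. In the second case, its profile is zero by maximality.

In the new frame, $|u^*|^2$ tends vaguely to zero. For each orthogonal frame, $|R_j^l|^2$ tends either to zero or to an atom of mass $M(R^l(0))\in\pi\mathbb Z$. By (14) and Lemma 5.1(ii), $\nu$ is a finite sum of atoms with masses in $\pi\mathbb Z$. This is a contradiction.

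Thus $\rho_j\to0$ in $L^2$. With Lemma 5.1(iii), this proves (b).

### 5.3. The case $n=1$

Translate so that $Z=\{0\}$. Up to a positive factor, the quadratic Taylor term of $\tau(T,\cdot)$ is $|z|^2+\operatorname{Re}(\gamma z^2)$ for some $\gamma\in\mathbb C$. The quadratic term on the left of (12) is then a positive multiple of $-\operatorname{Re}(\gamma z^2)-|\gamma|^2|z|^2$. It must be nonnegative, so $\gamma=0$. It follows that $N(T,\cdot)$ and its gradient vanish at $0$.

The implicit function theorem gives a smooth curve $y(t)$ of critical points of $\tau(t,\cdot)$ with $y(T)=0$. Divide $\tau$ and $N$ by $\partial\bar\partial\tau(t,y(t))$, and set $c(t)=N(t,y(t))$. The function $c$ is smooth and $c(T)=0$. By (12), $\tau(t,y(t))=|c(t)|^2$.

With $w=z-y(t)$ and $\delta=T-t$, Taylor's formula gives
$$\tau=(|c|^2+|w|^2)\big(1+O(\delta+|w|)\big),\qquad N=c+O\big((\delta+|w|)|w|\big).$$
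So for small $\delta$ and $w$,
$$u(t,z)=Q_{c(t)}(w)+O\Big(\frac{\delta+|w|}{|c|+|w|}\Big).$$
This shows that $|c|\,\|u(t)\|_\infty\to1$. It also shows that $u(t)-Q_c(\cdot-y)$ tends weakly to zero in the frame $(y,|c|)$. Since $u(t)\rightharpoonup u^*$ and $M(u(t))=M(u^*)+\pi$, expanding the square gives
$$\|u(t)-u^*-Q_c(\cdot-y)\|_2\to0.$$
This proves (c).

### 5.4. Arbitrary Schwartz data

Let $u_0\in\mathcal S$ and $T=T_+\le\infty$. Define $v$ by (3). It is a Schwartz solution on $(-\infty,T')$, where $T'=-1/T$.

The function $v(-1/t)$ is a rescaling of $e_{1/(4t),0}\,u(t)$. As $t\downarrow0$, $u(t)\to u_0$ in $L^2$. By Lemma 2.2(b), $v(-1/t)\in\mathcal G$ for small $t>0$. By Proposition 3.5, Sections 5.1–5.3 therefore apply to $v$ at the finite time $T'$.

If $n=0$, then $v$ continues past $T'$, so $u\in L^4([0,T)\times\mathbb C)$. Conversely, this bound makes $v$ converge in $L^2$ at $T'$, so $n=0$. This proves (a).

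Now transfer the decomposition of $v$ through (3). A term of scale $\lambda$ and centre $y$ becomes one of scale $t\lambda$ and centre $ty$. At $z=ty+t\lambda\zeta$, the phase in (3) is
$$\operatorname{Re}(yz)-\tfrac t2\operatorname{Re}y^2+\tfrac12t\lambda^2\operatorname{Re}\zeta^2.$$

If $T<\infty$, this phase is asymptotically constant on each term. If $T=\infty$, then $t\lambda^2\to0$ by Lemma 5.1(iii), so only the linear and constant phases remain. In that case the contribution of $v^*$ is asymptotic to a free wave.

Constant phases are absorbed into $c(t)$ or, along a subsequence, into $R^l$. This proves (b) and (c). ∎

## 6. Proof of Theorem 4

### 6.1. A conserved sign

Elements of $\mathcal S_{\rm sym}$ are even. For even $b\in\mathcal S$, the operator $K_b$ preserves parity and $C_b$ reverses it. Put
$$P(b)={\det}_2\big(I+K_b|_{H_{\rm even}}\big).$$
The nonzero eigenvalues on odd functions are the conjugates of those on even functions. Hence $D(b)=|P(b)|^2$.

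Write $b=|b|\omega$ with $\omega$ even and unimodular, and let
$$B=|b|^{1/2}\,\bar\partial^{-1}\,|b|^{1/2}:\ L^2_{\rm odd}\to L^2_{\rm even}.$$
On even functions, $K_b$ has the same nonzero eigenvalues, with multiplicity, as $-B\omega B^*\bar\omega$. The adjoint of this operator is unitarily equivalent to $-B\bar\omega B^*\omega$. So $P(\bar b)=\overline{P(b)}$. Rotation gives $P(b(i\cdot))=P(b)$. Therefore **$P$ is real on $\mathcal S_{\rm sym}$**.

Rotation also gives $\kappa(b(i\cdot))=\kappa(b)$ for all $b\in\mathcal S\setminus\Sigma$. Let $\psi$ and $\varphi$ be the normalized solutions for $b$ and $\bar b$. Integrating (4) for the pair $\varphi',\psi$ gives $\kappa(\bar b)=\overline{\kappa(b)}$. Hence
$$S(a(i\cdot))(z)=Sa(-iz),\qquad S\bar a(z)=\overline{Sa(-z)}.$$
So $S$ preserves $\mathcal G\cap\mathcal S_{\rm sym}$. Multiplication by $e_{t,0}$ preserves $\mathcal S_{\rm sym}$ as well.

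**Proposition 6.1.** If $u_0\in\mathcal G\cap\mathcal S_{\rm sym}$ and $P(u_0)<0$, then $T_+<\infty$.

*Proof.* Suppose $T_+=\infty$. By Proposition 3.5, $u(t)\in\mathcal G\cap\mathcal S_{\rm sym}$ for all $t\ge0$, and $u$ scatters. The function $P(u(t))$ is real, continuous and nonzero, so it stays negative.

By scattering, $u(t)$ is a rescaling of $e_{-t/4,0}f_t$, where $f_t$ converges in $L^2$. Lemma 2.2(b) gives $\|K_{u(t)}\|<1$ for large $t$. Then $P(\lambda u(t))$ is real and nonzero for $0\le\lambda\le1$. So $P(u(t))>0$, a contradiction. ∎

### 6.2. Proof of (a)

Take $b=f$ above, and let $A_1^{-1}\ge A_2^{-1}\ge\dots$ be the nonzero singular values of $B$. Then
$$P(Af)=\prod_j(1-A^2/A_j^2)\,e^{A^2/A_j^2},$$
which is negative for $A_{2j-1}<A<A_{2j}$. The set $Z(Af)$ is finite and rotation invariant, so it lies in $\{0\}$. It is therefore empty when $P(Af)\neq0$, and Proposition 6.1 applies.

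We show that $A_1<A_2$. The operator $\bar\partial^{-1}$ maps the angular mode $e^{il\theta}$ to $e^{i(l-1)\theta}$. On the mode $l=-m\le0$, the operator $f^{1/2}\bar\partial^{-1}f^{1/2}$ acts on $L^2(r\,dr)$ as the operator $B_m$ with kernel
$$2\sqrt{f(r)f(\rho)}\;\rho^m\,r^{-m-1}\,1_{\rho<r}.$$
On the mode $l=m+1$ it acts as $-B_m^*$. Exactly one of $-m$ and $m+1$ is odd. So the singular values of $B$ are those of $B_0,B_1,\dots$ taken together.

The kernels decrease strictly with $m$ on $\{\rho<r\}$, and each $B_m^*B_m$ has a positive kernel. By the Perron–Frobenius theorem, the top singular value of $B_0$ is simple and exceeds every $\|B_m\|$ with $m\ge1$. Thus $A_1<A_2$.

For $f=e^{-r^2}$, testing $B_0$ on $e^{-3r^2/2}$ gives
$$\|B_0\|^2\ge\frac34\int_0^\infty e^{-x}(1-e^{-2x})^2\,\frac{dx}x=\frac34\log\frac95>0.44.$$
Hence $A_1<1.51$. Also $\|B_m\|_{HS}^2=\int_0^1\frac{w^m}{1+w}\,dw$. Therefore
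$$A_2^{-2}\le\max(\log2-0.44,\ 1-\log2)<0.307,$$
and $A_2>1.8$.

Finally, let positive radial $f_j\in\mathcal S$ converge to $Q_1$ in $L^2$. The potential $Q_1$ has the zero mode $(\bar zQ_1,Q_1)$. So $K_{f_j}$ has eigenvalues tending to $-1$, and $\limsup A_1(f_j)\le1$. Amplitudes slightly above $A_1(f_j)$ give blow-up with mass arbitrarily close to $\pi$.

### 6.3. Proof of (b)

Let
$$\mathcal O=\{a\in\mathcal S_{\rm sym}:M(a)<2\pi,\ P(a)<0\}.$$
It contains the Gaussians with $1.51\le A\le1.8$, whose mass is $\pi A^2/2\le1.62\pi$.

If $a$ is even and $M(a)<2\pi$, then $Z(a)=-Z(a)$, and $Z(a)$ has at most one point by (8). So $Z(a)\subset\{0\}$. In particular $\mathcal O\subset\mathcal G$.

For $u_0\in\mathcal O$, put $s=Su_0$ and $F(t)=P(s_t)$. By Propositions 3.5 and 6.1, $T$ is finite and is the first positive zero of $F$. We have $n=1$, and $y(t)=0$ because $\tau$ is even in $z$. Since $D(s_t)=F(t)^2$, Section 5.3 gives
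$$|c(t)|\asymp|F(t)|\quad\text{near }T. \tag{15}$$

The function $c$ is smooth, and $S$ is a homeomorphism of $\mathcal G\cap\mathcal S_{\rm sym}$. So it suffices to show that all zeros of $F$ are simple for an open dense set of $s\in\mathcal S_{\rm sym}$ with $M(s)<2\pi$. By Lemma 2.2(b), the zeros lie in a compact interval, locally uniformly in $s$. This gives openness.

For density, let $F(t_0)=0$ and $b=s_{t_0}$. A determinant vanishes to order at least the dimension of the kernel, and $D(E_zb)$ vanishes to order two at $z=0$. So $\ker(I+K_b)$ has dimension two. Its even part is spanned by the first component $\chi_1$ of a zero mode $\chi$.

Using parity and the map $\varphi\mapsto\varphi'$, choose a zero mode $\varphi$ for $\bar b$ with $\varphi_1$ odd and $\varphi_2$ even. The functional $\ell(h)=\int\bar b\varphi_2h$ is nonzero on $H_{\rm even}$ and annihilates the range of $I+K_b$. The formula for the derivative of a determinant at corank one gives a constant $\gamma\ne0$ such that, for even $\beta$,
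$$dP(b)\beta=\gamma\,\ell\big(dK_b[\beta]\chi_1\big)=-\Lambda_{\varphi,\gamma\chi}(\beta).$$

By Lemma 2.3(a), the real part is nonzero for some $\beta\in\mathcal S$. We may take $\beta$ even, since $\varphi_1\chi_2$ and $\varphi_2\chi_1$ are even. Then $\tilde\beta=\beta+\overline{\beta(i\cdot)}$ lies in $\mathcal S_{\rm sym}$, and the symmetries of $P$ give
$$dP(b)\tilde\beta=2\operatorname{Re}\,dP(b)\beta\ne0.$$

By compactness, there are $\beta_1,\dots,\beta_m\in\mathcal S_{\rm sym}$ such that $0$ is a regular value of
$$(t,\varepsilon)\mapsto P\Big(e_{t,0}\big(s+\textstyle\sum_i\varepsilon_i\beta_i\big)\Big)$$
for $\varepsilon$ in a small ball of $\mathbb R^m$. By Sard's theorem, for almost every such $\varepsilon$ all zeros in $t$ are simple. This proves (b).

### 6.4. Proof of (c)

Take $s=A_1e^{-|k|^2}$, with $A_1$ the first critical amplitude of the Gaussian. Then $M(s)<2\pi$.

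The function $F(t)=P(s_t)$ is real analytic, because $s_t$ and $\bar s_t$ extend holomorphically to $|\operatorname{Im}t|<\frac12$ with values in $\mathcal S$. It is even, because $s_{-t}=\bar s_t$. It vanishes at $0$, and by Lemma 2.2(b) it is nonzero for large $t$.

Hence $s_t\in\mathcal G$ for small $t\neq0$, and $F(t)=O(t^2)$. The Schwartz solution $Ss_t$ blows up as $t\uparrow0$ with $n=1$, and (15) gives $|c(t)|\lesssim t^2$. A translation in time completes the proof. ∎
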